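# Configuration spaces of products and their homotopy invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wiltshire-Gordon showed that the configuration spaces of a product are determined by the graphical configuration spaces of its factors. We show that the ordinary configuration spaces suffice, and extend this to fibre bundles. For a closed manifold $M$, much less is needed. The configuration spaces of at most $n$ points in $M\times\mathbb R^k$, with their forgetful maps and permutations, depend only on the homotopy type of $M$ when $k\ge n$. After inverting 2, the same holds for smooth $M$ and every $n$ once $k\ge 2\dim M+1$. The fundamental group is arbitrary. We also extend Idrissi's invariance theorem for highly connected manifolds to topological manifolds.

## 1. Introduction

For a finite set $I$, let $\mathrm{Conf}_I(X)$ be the space of injections $I\to X$. These spaces form a contravariant functor on the category $\mathrm{FI}$ of finite sets and injections. Write $\mathrm{Conf}_{\le n}(X)$ for its restriction to sets of size at most $n$. An *equivalence* of diagrams is a zigzag of objectwise weak equivalences. It respects permutations, so it also identifies the unordered configuration spaces up to homotopy.

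For a graph $\Gamma$ on $I$, let $\mathrm{Conf}(\Gamma,X)\subset X^I$ consist of the tuples in which adjacent points are distinct.

### Previous results

The main theorem of Wiltshire-Gordon [WG] expresses $\mathrm{Conf}(-,X\times Y)$ as a homotopy Kan extension of $\mathrm{Conf}(-,X)\times\mathrm{Conf}(-,Y)$. Its input is the configuration spaces of both factors for all graphs. He deduces that $H_{mp+b}\mathrm{Conf}_n(X\times\mathbb C^p)$ stabilizes as $p\to\infty$, for a finite complex $X$. The product theorems for manifolds in [DHK, BW] take operadic modules or configuration categories as input.

It is natural to ask when the homotopy type of a factor is enough. The following is known for closed manifolds.

* Configuration spaces are not homotopy invariant [LS], but they are stably [AK, Kn, Ma].
* Invariance is conjectured for simply connected manifolds. For smooth ones it is known over $\mathbb R$ [I19, CW] and for two points (Schultz, see [I26]; see also [Le]).
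* Idrissi [I26, Theorem A] proved that $\mathrm{Conf}_{\le n}$ is a homotopy invariant of $n$-connected closed smooth manifolds. He notes that non-smooth manifolds would require new arguments.
* Raptis and Salvatore [RS] proved invariance of $\mathrm{Conf}_2(M\times\mathbb R)$. Jourdan [Jo], as summarized in [I26], deduces invariance of each space $\mathrm{Conf}_n(M\times\mathbb R)$ from a two-point equivalence lying over $M\times M$. These two results concern individual ordered spaces, whereas ours concern the whole diagram, including permutations.

### New results

For partitions of $I$, write $\pi\le\sigma$ if $\pi$ refines $\sigma$. For $x\in X^I$, let $\ker x$ be the partition into fibres of $x$. Put
$$X^{\le\pi}=\{x:\ker x\le\pi\},\qquad \Delta_\pi=\{x:\ker x\ge\pi\}.$$
Let $\mathcal T(I)$ be the poset of pairs $\pi\le\sigma$, with $(\pi,\sigma)\preceq(\pi',\sigma')$ if $\pi\le\pi'\le\sigma'\le\sigma$.

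**Theorem A.** *Let $X,X',Y,Y'$ be Hausdorff spaces.*

1. *For every graph $\Gamma$ on $I$ there is a weak equivalence*
$$\operatorname*{hocolim}_{(\pi,\sigma)\in\mathcal T(I)}\ X^{\le\pi}\times\prod_{\beta\in\sigma}\mathrm{Conf}(\Gamma|_\beta,Y)\longrightarrow\mathrm{Conf}(\Gamma,X\times Y).$$
*It is natural for graph injections and equivariant for groups acting on $X$ and $Y$.*
2. *If $\mathrm{Conf}_{\le n}(X)\simeq\mathrm{Conf}_{\le n}(X')$ and $\mathrm{Conf}_{\le n}(Y)\simeq\mathrm{Conf}_{\le n}(Y')$, then $\mathrm{Conf}_{\le n}(X\times Y)\simeq\mathrm{Conf}_{\le n}(X'\times Y')$.*
3. *Let $E\to X$ be a fibre bundle whose base and fibre are manifolds without boundary. Then $\mathrm{Conf}_{\le n}(E)$ is determined by $X$ and the fibre homotopy type of the diagram $\mathrm{Conf}_{\le n}(E/X)$ of fibrewise configuration spaces.*

**Corollary 1.** *For $X$ Hausdorff and $k\ge1$,*
$$\Sigma^\infty_+\mathrm{Conf}_n(X\times\mathbb R^k)\simeq\bigvee_\tau\ \bigvee_{w(\tau)}\Sigma^{(k-1)(n-|\tau|)}\operatorname{cofib}\big(\Sigma^\infty_+(X^n-\Delta_\tau)\to\Sigma^\infty_+X^n\big).$$
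*Here $\tau$ runs over the partitions of $\{1,\dots,n\}$, and $w(\tau)=\prod_{\beta\in\tau}(|\beta|-1)!$.*

Thus Wiltshire-Gordon's stable group for $m=2i$ is $\bigoplus_{|\tau|=n-i}H_{b+i}(X^n,X^n-\Delta_\tau)^{w(\tau)}$. Related homological splittings appear in [CT, Pe].

Write $\operatorname{cd}Z\le r$ if the cohomology of $Z$ vanishes above degree $r$ for all local coefficients.

**Theorem B.** *Let $f:(M,\partial M)\to(N,\partial N)$ be a homotopy equivalence of pairs, where $M,N$ are compact connected topological $d$-manifolds and $d\ge4$. Assume either*

* *(i) $\operatorname{cd}M\le d-n$, or*
* *(ii) $M$ is closed and $n$-connected.*

*Then there is an equivalence $\mathrm{Conf}_{\le n}(M)\simeq\mathrm{Conf}_{\le n}(N)$ which is $f$ on one-point configurations.*

For smooth manifolds, case (ii) is Idrissi's theorem. Case (i) and the non-smooth case of (ii) are new.

**Corollary 2.** *If $M$ and $N$ are homotopy equivalent closed connected topological manifolds, then for every Hausdorff space $Y$,*
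$$\mathrm{Conf}_{\le n}(M\times\mathbb R^n\times Y)\simeq\mathrm{Conf}_{\le n}(N\times\mathbb R^n\times Y).$$

*Proof.* Apply B(i) to $M\times D^n$ and $N\times D^n$, and then apply A(2). If $\dim M+n<4$, then either $n\le1$ or $M\cong N$. ∎

In particular, for $2p\ge n$, the ordered and unordered configuration spaces of $n$ points in $M\times\mathbb C^p$ are homotopy invariants of $M$. The next theorem removes the dependence on $n$.

**Theorem C.** *Let $M,N$ be homotopy equivalent closed connected smooth $d$-manifolds, and let $k\ge2d+1$. Put $\Lambda=\mathbb Z$ if realification $r:\widetilde K(M)\to\widetilde{KO}(M)$ is onto, and $\Lambda=\mathbb Z[\frac12]$ otherwise. For every $n$, the diagrams $\mathrm{Conf}_{\le n}(M\times\mathbb R^k)$ and $\mathrm{Conf}_{\le n}(N\times\mathbb R^k)$ are connected by a zigzag of maps that objectwise induce isomorphisms on $\pi_1$ and on $\pi_j\otimes\Lambda$ for $j\ge2$.*

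For example, there are infinitely many smooth manifolds $N\simeq\mathbb{CP}^3$ with distinct first Pontryagin classes. By Novikov's theorem, the manifolds $N\times\mathbb R^{13}$ are pairwise non-homeomorphic. Here $\Lambda=\mathbb Z$, so for every $n$ they have homotopy equivalent ordered and unordered configuration spaces.

We do not settle the conjecture for simply connected manifolds. Nor do we claim that the bounds are optimal or that inverting 2 is necessary.

**Sources of ideas.** Theorem B rests on a disjunction estimate, Proposition 4.2, in the spirit of Goodwillie and Klein [GK]. The induction on the number of points and the dimension count are as in [I26], but the estimate and the structure being extended are different. Theorem C adapts Sullivan's proof of the Adams conjecture [Su]. Galois actions on configuration spaces are also used in [BH, CH].

**Conventions.** Limits, colimits and automorphism spaces of diagrams are derived. An object is *$q$-connective* if its homotopy groups vanish below degree $q$. A map is *$q$-connected* if its homotopy fibres are nonempty and $q$-connective. Cubes $T\mapsto Z_T$, $T\subset I$, are contravariant. A cube is *$q$-cartesian* if $Z_I\to\operatorname{holim}_{T\subsetneq I}Z_T$ is $q$-connected. For a pointed cube, $\mathrm tZ$ denotes the fibre of this map.

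## 2. Products and bundles

We use [Lu, Theorem A.3.1]. Let $c\mapsto U_c$ be an order-preserving family of open subsets of a space $Z$. If the poset $\{c:z\in U_c\}$ is weakly contractible for each $z\in Z$, then $\operatorname{hocolim}U_c\to Z$ is a weak equivalence.

**Proof of A(1).** The displayed products form an order-preserving family of open subsets of $X^I\times Y^I$. They lie in $\mathrm{Conf}(\Gamma,X\times Y)$, because two indices with equal $X$-coordinates belong to one block of $\sigma$.

Fix $(x,y)\in\mathrm{Conf}(\Gamma,X\times Y)$ and put $\kappa=\ker x$. This point belongs to the set indexed by $(\kappa,\kappa)$. If it belongs to the set indexed by $(\pi,\sigma)$, it also belongs to the one indexed by $(\kappa,\sigma)$. The natural zigzag
$$(\pi,\sigma)\succeq(\kappa,\sigma)\preceq(\kappa,\kappa)$$
therefore contracts the relevant poset. Naturality comes from pulling back partitions along injections. ∎

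**Proof of A(2).** For a contravariant diagram $A$ on $\mathrm{FI}_{\le n}$, define another by
$$(X\star A)(I)=\operatorname*{hocolim}_{\mathcal T(I)}\ X^{\le\pi}\times\prod_{\beta\in\sigma}A(\beta).$$
The functor $X\star-$ preserves equivalences, and $X\star\mathrm{Conf}_{\le n}(Y)\simeq\mathrm{Conf}_{\le n}(X\times Y)$. So we may replace $Y$ by $Y'$. Now exchange the two factors and replace $X$ by $X'$. ∎

**Proof of Corollary 1.** Consider forests $\Phi$ on $\{1,\dots,n\}$ in which each vertex has at most one smaller neighbour. Exactly $w(\tau)$ of them have component partition $\tau(\Phi)=\tau$.

Let $A_\Phi(\sigma)$ be $(S^{k-1})^{\wedge\,\mathrm{edges}(\Phi)}$ if $\sigma\ge\tau(\Phi)$, and a point otherwise. The directions of the edges give maps $(\prod_{\beta\in\sigma}\mathrm{Conf}_\beta\mathbb R^k)_+\to A_\Phi(\sigma)$, natural in $\sigma$. The resulting cohomology classes are the standard basis of Arnold and Cohen. Hence
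$$\Sigma^\infty_+\prod_{\beta\in\sigma}\mathrm{Conf}_\beta\mathbb R^k\simeq\bigvee_\Phi\Sigma^\infty A_\Phi(\sigma)$$
naturally in $\sigma$.

Insert this in A(1). The summand for $\Phi$ is a sphere smashed with the cofibre of
$$\operatorname*{hocolim}_{\sigma\not\ge\tau(\Phi)}X^{\le\pi}\to\operatorname*{hocolim}_{\mathcal T}X^{\le\pi}.$$
The contraction used for A(1) identifies this map with $X^n-\Delta_{\tau(\Phi)}\to X^n$. ∎

**Proof of A(3).** Let $A$ be a contravariant $\mathrm{FI}_{\le n}$-diagram of Serre fibrations over $X$. Then $A_\sigma=\prod_{\beta\in\sigma}A(\beta)$ is a Serre fibration over $\Delta_\sigma$. For $\pi\le\sigma$, the forgetful maps give $A_\sigma\to A_\pi$ over $\Delta_\sigma\subset\Delta_\pi$.

Let $F_i$ be the face of the standard $r$-simplex spanned by $0,\dots,i$. An $r$-simplex of $\mathrm{Exit}(X^I)$ is a map $u:F_r\to X^I$ such that $\ker u$ has a constant value $\sigma_i$ on each $F_i-F_{i-1}$. Define an $r$-simplex of $(X\ltimes A)(I)$ to be such a $u$ together with lifts $a_i:F_i\to A_{\sigma_i}$ compatible under the forgetful maps. This is functorial in $I$ and $A$.

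The projection $(X\ltimes A)(I)\to\mathrm{Exit}(X^I)$ is a left fibration. Indeed, a horn $\Lambda^r_j$ with $j<r$ contains $F_{r-1}$, so only $a_r$ has to be extended, and $A_{\sigma_r}\to\Delta_{\sigma_r}$ is a Serre fibration. Consequently
$$(X\ltimes A)(I)\simeq\operatorname*{hocolim}_{x\in\mathrm{Exit}(X^I)}\ \prod_{\beta\in\ker x}A(\beta)_{x(\beta)}.\tag{2.1}$$
In particular, $X\ltimes-$ preserves fibrewise equivalences.

For $A=\mathrm{Conf}_{\le n}(E/X)$, a simplex is precisely a lift of $u$ to $\mathrm{Conf}_I(E)$. So $(X\ltimes A)(I)$ is the exit-path simplicial set of the manifold $\mathrm{Conf}_I(E)$, stratified by coincidences in $X$. This finite stratification is locally that of a linear arrangement, hence conical. By [Lu, Corollary A.9.4], its exit-path simplicial set includes into the singular complex by a weak equivalence. Thus $X\ltimes A\simeq\mathrm{Conf}_{\le n}(E)$. ∎

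## 3. Making a map injective at one point

In §§3–4 we assume $d\ge4$. For an interior point $y$ of a $d$-manifold $Q$, the *link* $L(Q,y)$ is the space of paths $\gamma$ in $Q$ with $\gamma^{-1}(y)=\{0\}$. Evaluation at 1 is a fibration $L(Q,y)\to Q-y$. Radial paths in a chart give a weak equivalence $S^{d-1}\to L(Q,y)$ [Fa].

Let $C$ be a compact connected $d$-manifold. Let $B\subset C$ be a standard ball in a boundary chart, with centre $x$. We assume that its boundary sphere $S=H_+\cup H_-$ meets $\partial C$ exactly in the hemisphere $H_+$. Put $C'=\overline{C-B}$ and $\partial'=C'\cap\partial C$, so that $\partial C'=\partial'\cup H_-$. Choose a base point $*\in H_+\cap H_-$.

Let $A(C)$ be the space of maps $h:C\to C$ fixing $\partial C\cup\{x\}$ pointwise. Let $A^\circ(C)$ be the subspace where $h^{-1}(x)=\{x\}$. Define
$$W(C)=\operatorname{hofib}_{\mathrm{id}}\big(A^\circ(C)\to A(C)\big).$$
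Extension by the identity makes $W$ functorial for codimension-zero inclusions.

**Proposition 3.1.** *Let $T\mapsto C_T$ be a cube, possibly of dimension zero, of such manifolds and inclusions, all with the same $B$ and $H_+$. Let $q\ge0$, and suppose that the total fibre $\mathrm t\,\Sigma^\infty(\Omega C)^j$ of reduced suspension spectra is $q$-connective for every $j\ge1$. Then $\mathrm tW(C)$ is $e$-connective, where $e=q+d-2$.*

*Proof.* All identifications below are natural in $C$.

**Step 1: a model for $W$.** Viewing $B$ as the cone on $S$ gives
$$A^\circ(C)=\mathrm{Map}_{\partial C}(C'\cup S,\,C-x)\times_{\mathrm{Map}(S,\,C-x)}\mathrm{Map}(S,L(C,x)).\tag{3.1}$$
This is a homotopy pullback. The space $A(C)$ has the same description, with $C-x$ replaced by $C$ and the link replaced by the contractible space of all paths from $x$.

The map $C-x\to C$ is equivalent to the projection $C'\vee S\to C'$. Its homotopy fibres form a family $\mathcal F$ of pointed spaces over $C'$, with
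$$\mathcal F_y=S\wedge\mathrm{Path}(*,y)_+.$$
Put $F=\mathcal F_*=S\wedge\Omega C_+$, and let $\iota:S\to F$ be the inclusion at the constant loop. Taking homotopy fibres termwise in (3.1) gives
$$W\simeq\mathrm{Sec}(C',\partial';\mathcal F)\times^h_{\mathrm{Map}(S,F)}\mathrm{Map}(S,S).\tag{3.2}$$
Here the sections are trivial on $\partial'$. A section $s$ maps to $\iota+s|_{H_-}$, where the summand $\iota$ comes from $H_+$. A map $\alpha:S\to S$ maps to $\iota\alpha$.

Evaluate at $*$, and translate by $\iota$ in the fibre. We obtain a fibre sequence
$$W_0\to W\to K,\tag{3.3}$$
where $K=\operatorname{hofib}(\iota)$ and $W_0=\mathrm{Sec}(C',\partial';\mathcal F)\times^h_{\Omega^{d-1}F}\Omega^{d-1}S$.

**Step 2: the fibre $W_0$.** The Goodwillie tower $\{P_j\}$ of the identity converges on simply connected spaces. Its layers are $\Omega^\infty\mathbf D_j$, where
$$\mathbf D_jY=(\partial_j\wedge Y^{\wedge j})_{h\Sigma_j}$$
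and $\partial_j$ is a wedge of spheres of dimension $1-j$ [Go2, AM].

Apply the tower fibrewise to $\mathcal F$, and to $F$ and $S$. This gives a tower converging to $W_0$, with layers $\Omega^\infty\mathbf W_j$, where
$$\mathbf W_j=\operatorname{cofib}\big(\Sigma^{-d}\mathbf D_jS\to\Sigma^{-d}\mathbf D_jF\to\mathrm{Sec}(C',\partial C';\mathbf D_j\mathcal F)\big).$$
The second map inserts a section supported in a small ball.

For a parametrized spectrum $\mathcal E$, Poincaré duality gives
$$\mathrm{Sec}(C',\partial C';\mathcal E)\simeq\operatorname*{hocolim}_{y\in C'}\mathcal E_y\wedge S^{-T_y},$$
compatibly with extension by zero. Here $S^{T}$ is the tangent spherical fibration. This holds for topological manifolds, since compactly supported sections form a cosheaf with the indicated values on charts.

Thus $\mathbf W_j=(\partial_j\wedge Z_j)_{h\Sigma_j}$, where $Z_j$ is the cofibre of the composite of spectra
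$$\Sigma^{-d}S^{\wedge j}\to\Sigma^{-d}F^{\wedge j}\to\operatorname*{hocolim}_{y}\mathcal F_y^{\wedge j}\wedge S^{-T_y}.$$
The last term is a Thom spectrum over the space of $j$ paths from $*$ with a common endpoint. That space is equivalent to its subspace where the first path is constant. Hence
$$\Sigma^{-d}S\wedge F^{\wedge(j-1)}\xrightarrow{\ \simeq\ }\operatorname*{hocolim}_y\mathcal F_y^{\wedge j}\wedge S^{-T_y}.\tag{3.4}$$
Non-equivariantly, therefore, $Z_j\simeq\Sigma^{j(d-1)-d}\Sigma^\infty(\Omega C)^{j-1}$.

It follows that $\mathbf W_1=0$ and that $\mathrm t\mathbf W_j$ is $\big((j-1)(d-2)-1+q\big)$-connective. This number is $e-1\ge1$ for $j=2$, and at least $e+1$ for $j\ge3$. So $\mathrm tW_0$ is $(e-1)$-connective, and
$$\pi_{e-1}\mathrm tW_0\cong\pi_{e-1}\mathrm t\mathbf W_2.\tag{3.5}$$

**Step 3: the base $K$.** Let $F'$ be the fibre of the retraction $F\to S$ induced by $\Omega C\to*$. Then $K\simeq\Omega F'$.

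The $j$-th layer of the resulting tower for $F'$ is given by the spectrum $(\partial_j\wedge S^{\wedge j}\wedge\Sigma^\infty(\Omega C)^j)_{h\Sigma_j}$. Its total fibre is $\big(j(d-2)+1+q\big)$-connective. Hence $\mathrm tK$ is $e$-connective, and
$$\pi_e\mathrm tK=\pi_{e+1}\mathrm tF'\cong\pi_{e+1}\mathrm t\big(S\wedge\Sigma^\infty\Omega C\big).\tag{3.6}$$

**Step 4: the bottom groups cancel.** It remains to show that the boundary map $\pi_e\mathrm tK\to\pi_{e-1}\mathrm tW_0$ of (3.3) is onto.

By (3.2), the looped evaluation fibration
$$\Omega^dF\to\Omega_\iota\mathrm{Map}(S,F)\to\Omega F$$
maps to (3.3). Let $\delta$ be its boundary map, which is natural in spaces $F$ under $S$. For $a\in\pi_{e+1}\mathrm tF'$, we claim that $\delta(a)$ has the same image in $\pi_{e+d-1}\mathrm tP_2F$ as $\pm\,\iota\wedge a\in\pi_{e+d-1}\mathrm t\mathbf D_2F$.

By naturality it suffices to treat the universal example. This is the cube with $S\vee S^{e+1}$ at its initial vertex and $S$ elsewhere, with $a$ the inclusion of $S^{e+1}$. For this cube, $\pi_*\mathrm tP_2$ injects into $\pi_*P_2(S\vee S^{e+1})$.

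By G. W. Whitehead's theorem [Wh], $\delta(a)$ is the Whitehead product $\pm[\iota,a]$. This generates the bottom homotopy group $\mathbb Z$ of the fibre of $S\vee S^{e+1}\to S\times S^{e+1}$. That group maps isomorphically to the bottom group of the cross-effect $\Omega^\infty\Sigma^{-1}(S\wedge S^{e+1})$ of $P_2$, which is generated by $\iota\wedge a$. The claim follows.

Under (3.5), the boundary of $a$ is therefore the image of $\pm\,\iota\wedge a$. By (3.4) and (3.6), these classes exhaust the bottom group $\pi_{e-1}\mathrm t(\partial_2\wedge Z_2)$. That group surjects onto the bottom group of the homotopy orbits $\mathrm t\mathbf W_2$. ∎

## 4. Proof of Theorem B

We may assume $n\ge2$. Write $\mathring M$ for the interior of $M$. A collar shows that $\mathrm{Conf}_{\le n}(\mathring M)\simeq\mathrm{Conf}_{\le n}(M)$.

### 4.1. A correspondence between the configuration spaces

Fix $x\in\mathrm{Conf}_I(\mathring M)$. For $T\subset I$, let $G_T$ be the space of maps $g:M\to N$ that agree with $f$ on $\partial M$ and satisfy
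$$g(x_l)\in\mathring N,\qquad g^{-1}(g(x_l))=\{x_l\}\qquad(l\in T).$$
Let $\bar G_T$ be the homotopy fibre of $G_T\to G_\emptyset$ over $f$.

Letting $x$ vary gives a space $\mathcal W_I$ with fibre $\bar G_I$ over $x$. These spaces form a contravariant $\mathrm{FI}$-diagram, with natural maps
$$\mathrm{Conf}_I(\mathring M)\xleftarrow{\ \mathrm{pr}\ }\mathcal W_I\xrightarrow{\ \mathrm{ev}\ }\mathrm{Conf}_I(N),\qquad \mathrm{ev}(x,g)=g\circ x.$$
The action on $\mathrm{Conf}_I(\mathring M)$ of the homeomorphisms fixing $\partial M$ has local sections. So the pairs $(x,g)$ form a fibre bundle over $\mathrm{Conf}_I(\mathring M)$, and $\mathrm{pr}$ is a Serre fibration. Since the base is connected, the cube $\bar G$ is independent of $x$ up to equivalence.

By the Hopf–Epstein theorem [Ep, Theorem 4.1], a map of absolute degree one in dimension at least three is homotopic, as a map of pairs, to one that is a homeomorphism over a disc. So we may assume that $f$ is a homeomorphism over an open disc in $\mathring N$, with preimage $U$.

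We choose $x$ as follows.

* If $\partial M\neq\emptyset$, take a boundary chart meeting $U$. Choose the points $x_l$, and small disjoint round balls $B_l$ around them, in the intersection.
* If $M$ is closed, first choose an extra round ball $B_o\subset U$ with centre $x_o$. Then make the same choices in $M-\mathring B_o$.

Put $y_l=f(x_l)$ and $C_T=M-\bigcup_{l\in T}\mathring B_l$.

Each map $f:M-x_T\to N-y_T$ is a homotopy equivalence. It is an isomorphism on $\pi_1$, and it is an isomorphism on homology with local coefficients by excision and the five lemma.

**Lemma 4.1.** *Let $i\notin T$, and form $W(C_T)$ using the point $x_i$. Extension by the identity followed by composition with $f$ gives a weak equivalence*
$$W(C_T)\to\operatorname{hofib}_f(G_{T\cup i}\to G_T),$$
*natural in $T$.*

*Proof.* If a map of Serre fibrations covers a weak equivalence, its homotopy fibres may be computed on the fibres. We apply this three times to $G_{T\cup i}\to G_T$.

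First evaluate at $x_T$. Both spaces are bundles over $\mathrm{Conf}_T(\mathring N)$, so we may impose $g(x_T)=y_T$.

Next evaluate at $x_i$. The first space is a bundle over $\mathring N-y_T$. The second is a Serre fibration over $N-y_T$, by homotopy extension near $x_i$. So we may impose $g(x_i)=y_i$.

Finally restrict to the balls $B_l$, $l\in T$. Such a restriction is a map from $\partial B_l$ to the link of $y_l$, with the other relevant points of $y$ deleted from $N$. The links for the two spaces are equivalent. Restriction is a Serre fibration, by homotopy extension over collars of the $\partial B_l$. So we may impose $g=f$ on these balls.

We are left with the space of maps $C_T\to N-y_T$ equal to $f$ on $\partial C_T\cup\{x_i\}$, and its subspace where $g^{-1}(y_i)=\{x_i\}$. Both have pullback descriptions as in (3.1). The map $f$ is an equivalence on $C_T$, on $C_T-x_i$ and on the link of $x_i$. Hence composition with $f$ maps $A(C_T)$ and $A^\circ(C_T)$ to these two spaces by weak equivalences. ∎

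### 4.2. The disjunction estimate

**Proposition 4.2.** *For $|I|=m\ge1$, the cube $\bar G$ is $m(d-2)$-cartesian and its vertices are connected. If $M$ is closed and 2-connected, then $\bar G_{\{i\}}$ is $d$-connective.*

*Proof.* Write $\mathrm t_I$ for the total fibre at $f$, which is the same for $G$ and $\bar G$. We show that it is $m(d-2)$-connective.

*The case $\partial M\ne\emptyset$.* Fix $i\in I$ and put $J=I-i$. By Lemma 4.1, $\mathrm t_I$ is the total fibre of $T\mapsto W(C_T)$, $T\subset J$. For $B$ we take a thin ball that contains $x_i$, reaches the boundary and avoids the other $B_l$.

The cube $C_T$ is equivalent to $M\vee\bigvee_{l\in T}S^{d-1}$, with collapse maps. Thus
$$\Omega C_T\simeq\Omega M\times\Omega\Sigma\bigvee_{l\in T}V_l,\qquad V_l=S^{d-2}\wedge\Omega M_+.$$
By the James splitting, $\Sigma^\infty(\Omega C_T)^j$ is naturally a wedge of smash products of copies of $\Omega M$ and the $V_l$. Its total fibre consists of the summands involving every $l\in J$, so it is $(m-1)(d-2)$-connective. Proposition 3.1 gives the claim.

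*A weak estimate for closed $M$.* We show that for $m\ge2$ the cube $G$ is $(\lambda-1)$-cartesian, where $\lambda=(m-1)(d-2)$. We use the standard rules for cubes [Go1, §§1–2].

For any $z\in\mathrm{Conf}_I(N)$, the cube $N_T=N-z_T$ is strongly cocartesian with $(d-1)$-connected edges. By the higher Blakers–Massey theorem it is $(m(d-2)+1)$-cartesian. By the Fadell–Neuwirth fibrations, $T\mapsto\mathrm{Conf}_T(N)$ is then $(\lambda+1)$-cartesian.

So it suffices to treat, for each $z$, the cube of fibres of $G_T\to\mathrm{Conf}_T(N)$ over $z_T$. This cube is the homotopy pullback of
$$\mathrm{Map}(C_I,N_T)\longrightarrow\prod_{l\in I}\mathrm{Map}(\partial B_l,N_T)\longleftarrow\prod_{l\in I}R_{l,T}.$$
Here $R_{l,T}$ is $\mathrm{Map}(B_l,N_T)$ for $l\notin T$, and $\mathrm{Map}(\partial B_l,L(N_{T-l},z_l))$ for $l\in T$.

By dimension, the left cube is $(\lambda-1)$-cartesian and the middle cube is $\lambda$-cartesian. In $R_{l,T}$, the face $l\in T$ consists of equivalences and the opposite face is $(\lambda+1)$-cartesian. So the right cube is $\lambda$-cartesian, and the weak estimate follows.

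*The closed case.* Consider the fibre sequence
$$\mathrm t_{I\cup o}\to\mathrm t\big(T\mapsto G_{T\cup o}\big)\to\mathrm t_I.\tag{4.1}$$
The argument for manifolds with boundary, with $M-\mathring B_o$ in place of $M$, shows that the middle term is $m(d-2)$-connective. The weak estimate for $I\cup o$ shows that the second map is $(m(d-2)-1)$-connected. Hence $\mathrm t_I$ is $m(d-2)$-connective.

Suppose that $m=1$ and $M$ is 2-connected. The middle term of (4.1) is $W(M-\mathring B_o)$, which is $d$-connective by Proposition 3.1 with $q=2$. The left term is $2(d-2)$-connective, by the result for two points. So $\bar G_{\{i\}}=\mathrm t_I$ is $d$-connective.

*Base points.* The limit of $\bar G$ over any downward closed family of subsets is built from the contractible space $\bar G_\emptyset$ by fibrations with the connected fibres $\mathrm t_T$. All these limits are therefore connected, and the estimate at the single base point $f$ suffices. ∎

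### 4.3. Constructing the equivalence

Put $Q_m=\mathrm{Conf}_m(\mathring M)/\Sigma_m$. We claim that
$$\operatorname{cd}Q_m\le m(d-2)+m+1-n,\tag{4.2}$$
for $m\ge1$ in case (i) and for $m\ge2$ in case (ii).

First consider ordered configurations. In case (i), the bound for $m=1$ is the hypothesis. In case (ii), $\mathrm{Conf}_2M$ is simply connected, and $H^j(\mathrm{Conf}_2M)\cong H_{2d-j}(M^2,\Delta)$ vanishes for $2d-j\le n$, with any coefficients. Each further point adds at most $d-1$, because the Fadell–Neuwirth fibre is a connected open manifold.

The bound passes to $Q_m$. Indeed, $Q_m$ has finite cohomological dimension, its top cohomology is right exact, and every local system is a quotient of one pushed forward from the finite cover.

Extending a map of diagrams $Z\to Z'$ from $\mathrm{FI}_{\le m-1}$ to $\mathrm{FI}_{\le m}$ amounts to lifting $Z_m\to\operatorname{holim}_{T\subsetneq[m]}Z'_T$ equivariantly to $Z'_m$. So extensions of a homotopy section of $\mathrm{pr}$ to arity $m$ are sections of a fibration $\mathcal E_m\to Q_m$. Its fibre is the total fibre of $\bar G$, which is $m(d-2)$-connective.

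**Arities below $n$.** For $m\le n-1$, all obstructions vanish by (4.2). For $m=1$ in case (ii), they vanish by the last assertion of Proposition 4.2. We obtain a section $s$ of $\mathrm{pr}$ over $\mathrm{FI}_{\le n-1}$. Put $\phi=\mathrm{ev}\circ s$.

**Arity $n$.** Here we extend only $\phi$. Its extensions are sections of a fibration $\mathcal E'\to Q_n$, and $\mathrm{ev}$ gives a map $\mathcal E_n\to\mathcal E'$ over $Q_n$.

This map is nullhomotopic on each fibre. To see this, note that $g\in G_{T-\{n\}}$ already sends $x_T$ to a configuration. So the map of cubes $\bar G_T\to\mathrm{Conf}_T(N)$ factors through the cube $T\mapsto\bar G_{T-\{n\}}$, which is cartesian.

Put $\nu=n(d-2)$. By (4.2) and [Wa], we may replace $Q_n$ by a CW complex of dimension at most $\nu+1$. Choose a section of $\mathcal E_n$ over the $\nu$-skeleton. On the boundary of each $(\nu+1)$-cell it gives a sphere in the fibre of $\mathcal E_n$, and this sphere becomes null in the fibre of $\mathcal E'$. So the induced section of $\mathcal E'$ extends over $Q_n$. This defines $\phi$ on $\mathrm{FI}_{\le n}$.

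**The map $\phi$ is an equivalence.** The paths from $f$ contained in $\mathcal W$ show that $\phi_1\simeq f$. Let $2\le m\le n$, and assume that $\phi_{m-1}$ is an equivalence. Fix $x\in\mathrm{Conf}_{m-1}(\mathring M)$, and let $g$ be the map determined by $s(x)$.

Over the Fadell–Neuwirth fibre $\mathring M-x$, the map $\phi_m$ comes from a section of $\mathcal E_m$. For $m=n$ this holds because $d\le\nu$, so that the map $\mathring M-x\to Q_n$ deforms into the $\nu$-skeleton. Moreover, $\mathrm{ev}$ on $\mathcal W_m$ factors, over $\mathrm{Conf}_{m-1}(N)$, through
$$\mathcal W_{m-1}\times_{\mathrm{Conf}_{m-1}(\mathring M)}\mathrm{Conf}_m(\mathring M).$$
Therefore the map induced by $\phi_m$ on Fadell–Neuwirth fibres is homotopic to $g:\mathring M-x\to N-g(x)$.

The space $\mathcal W_{m-1}$ is connected, and at the point given by $f$ this map of complements is an equivalence. So it is an equivalence at every point of $\mathcal W_{m-1}$. Hence $\phi_m$ is an equivalence, and Theorem B is proved. ∎

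## 5. Proof of Theorem C

We may assume $d\ge3$, since otherwise $M$ and $N$ are diffeomorphic. Fix $n$. For $a\ge3$, put $E_a=\mathrm{Conf}_{\le n}(\mathbb R^a)$, a diagram of simply connected spaces. Let $\mathcal A_a$ be the universal cover of $B\mathrm{Aut}(E_a)$. The linear action gives a map $j:BSO(a)\to\mathcal A_a$. A hat denotes completion at a prime $p$.

**Lemma 5.1.** *The space $\mathcal A_a$ has finitely generated homotopy groups. If $L$ is $\Lambda$-localization or $p$-completion, then $L\mathcal A_a$ is the universal cover of $B\mathrm{Aut}(LE_a)$.*

*Proof.* Each $\mathrm{Conf}_m(\mathbb R^a)$ is equivalent to a finite free $\Sigma_m$-complex. The values of a representable diagram are finite free $\Sigma_m$-sets. Attaching cells by downward induction on $m$ therefore expresses $E_a$ as a finite cell complex of representables.

Hence $\mathrm{Map}(LE_a,LE_a)\simeq\mathrm{Map}(E_a,LE_a)$ is built from the spaces $L\mathrm{Conf}_m(\mathbb R^a)$ by finitely many homotopy pullbacks. The same description holds without $L$. Base-point components of homotopy pullbacks of nilpotent spaces of finite type are again nilpotent of finite type, and their formation commutes with $L$ [MP, Chapters 4, 6 and 11]. Apply this at the identity and deloop. ∎

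By the equivariance in Theorem A(1), the functor $\mathbb R^b\star-$ gives a map
$$\mu:BSO(b)\times\mathcal A_a\to\mathcal A_{a+b},\qquad\mu\circ(1\times j)\simeq j\circ\oplus.\tag{5.1}$$

This functor preserves mod $p$ homology equivalences. So $A\mapsto(\mathbb R^b\star A)^\wedge$ defines a compatible map $BSO(b)\times B\mathrm{Aut}(\hat E_a)\to B\mathrm{Aut}(\hat E_{a+b})$. Lift it to universal covers and complete the first factor. By Lemma 5.1 the result is $\hat\mu$. Consequently, for each deck transformation $\theta$ of $\hat{\mathcal A}_a$ there is a deck transformation $\theta'$ of $\hat{\mathcal A}_{a+b}$ with
$$\hat\mu\circ(1\times\theta)\simeq\theta'\circ\hat\mu.\tag{5.2}$$

Let $\mathrm{Gr}$ be a Grassmannian of complex $c$-planes, $c\ge2$. Let $\kappa:\mathrm{Gr}\to\mathcal A_{2c}$ be the composite of $j$ with the map classifying the tautological bundle.

**Lemma 5.2.** *For each integer $q$ prime to $p$, there is a self-equivalence $\sigma$ of $\widehat{\mathrm{Gr}}$ such that:*

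* *$\sigma$ acts on the reduced tautological class in $p$-adic $K$-theory by the Adams operation $\psi^q$;*
* *$\hat\kappa\sigma\simeq\theta\hat\kappa$ for some deck transformation $\theta$.*

*Proof.* The fibrewise configuration spaces of the tautological bundle form an $\mathrm{FI}_{\le n}$-diagram of simply connected smooth varieties over $\mathrm{Gr}$. This whole diagram is defined over $\mathbb Q$.

The $p$-completed étale homotopy type is functorial, and on these varieties it agrees with the $p$-completion of the complex points [Fr]. So each element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ gives an automorphism of the completed diagram, covering a self-equivalence $\sigma$ of $\widehat{\mathrm{Gr}}$. By Sullivan [Su], $\sigma$ acts on the tautological class as the Adams operation determined by the cyclotomic character. This character surjects onto $\mathbb Z_p^\times$, so we can realize $\psi^q$.

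The completed diagram is a fibration over $\widehat{\mathrm{Gr}}$ with fibre $\hat E_{2c}$. Its classifying map lifts to $\hat\kappa$, since this is true after restriction to $\mathrm{Gr}$ and $\hat{\mathcal A}_{2c}$ is $p$-complete. The automorphism shows that $\hat\kappa\sigma$ and $\hat\kappa$ become homotopic in $B\mathrm{Aut}(\hat E_{2c})$. They therefore differ by a deck transformation. ∎

**Proposition 5.3.** *Let $\xi:M\to BSO(k)$, $k\ge2d+1$, be stably fibre homotopically trivial. Then $j\xi$ is nullhomotopic in the localization $(\mathcal A_k)_\Lambda$.*

*Proof.* Maps from a finite complex to a simply connected space of finite type over $\Lambda$ are distinguished by their completions at the primes not invertible in $\Lambda$ [MP, Theorem 13.1.1]. Fix such a prime $p$.

Adams's theorem $J'=J''$ [Ad] implies that, for every $t$, the stable class of $\xi$ lies in $\sum_\ell\ell^t(\psi^\ell-1)\widetilde{KO}(M)$. On $\widetilde{KO}(M)\otimes\mathbb Z_p$, the operations $\psi^\ell$ with $p\nmid\ell$ extend to a continuous action of $\mathbb Z_p^\times/\pm1$. Let the integer $q$ topologically generate this group. Letting $t\to\infty$ gives
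$$\xi\in(\psi^q-1)\big(\widetilde{KO}(M)\otimes\mathbb Z_p\big).$$

Realification is onto $p$-adically, automatically for odd $p$ and by hypothesis for $p=2$. It commutes with $\psi^q$. Hence
$$\xi=r\psi^qz-rz\qquad\text{for some }z\in\widetilde K(M)\otimes\mathbb Z_p.$$

Put $c=\lceil d/2\rceil$ and $b=k-2c\ge d$. Choose $\mathrm{Gr}$ so large that $\mathrm{Gr}\to BU$ is $d$-connected. Represent $z$ by a map $z:M\to\widehat{\mathrm{Gr}}$, and $-rz$ by a map $w:M\to BSO(b)^\wedge$.

Since $k>d$, maps $M\to BSO(k)^\wedge$ are determined by their stable classes. So $\xi\simeq w\oplus r\sigma z$, while $w\oplus rz$ is null. By (5.1), (5.2) and Lemma 5.2,
$$\hat j\xi\simeq\hat\mu(w,\hat\kappa\sigma z)\simeq\theta'\hat\mu(w,\hat\kappa z)\simeq\theta'\hat j(w\oplus rz)\simeq *.\qquad∎$$

**End of the proof.** Let $f:M\to N$ be a homotopy equivalence. Let $\xi$ be the rank $k$ bundle with stable class $f^*TN-TM$. By Atiyah [At], $\xi$ is stably fibre homotopically trivial, and in particular orientable. By Mazur [Mz], its total space is diffeomorphic to $N\times\mathbb R^k$, since $k\ge d+2$.

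By Proposition 5.3 and Lemma 5.1, the fibrewise $\Lambda$-localization of $\mathrm{Conf}_{\le n}(\xi/M)$ is trivial. So $\mathrm{Conf}_{\le n}(\xi/M)$ and $M\times E_k$ are connected by a zigzag of diagrams of fibrations over $M$. In this zigzag all fibres are simply connected and all maps are fibrewise $\Lambda$-homology equivalences.

Apply $M\ltimes-$. By the proof of A(3), the two ends become $\mathrm{Conf}_{\le n}(N\times\mathbb R^k)$ and $\mathrm{Conf}_{\le n}(M\times\mathbb R^k)$.

By (2.1), each term is a homotopy colimit of simply connected spaces over $\mathrm{Exit}(M^I)$. It therefore has fundamental group $\pi_1M^I$, and its universal cover is the corresponding colimit over the universal cover of $\mathrm{Exit}(M^I)$. The maps of universal covers are thus $\Lambda$-homology equivalences. So they induce isomorphisms on $\pi_j\otimes\Lambda$ for $j\ge2$. ∎

## References

[Ad] J. F. Adams, *On the groups J(X)*, II and III, Topology 3 (1965).

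[AK] M. Aouina, J. R. Klein, *On the homotopy invariance of configuration spaces*, Algebr. Geom. Topol. 4 (2004).

[AM] G. Arone, M. Mahowald, *The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres*, Invent. Math. 135 (1999).

[At] M. F. Atiyah, *Thom complexes*, Proc. London Math. Soc. 11 (1961).

[BH] P. Boavida de Brito, G. Horel, *On the formality of the little disks operad in positive characteristic*, J. London Math. Soc. 104 (2021).

[BW] P. Boavida de Brito, M. Weiss, *The configuration category of a product*, Proc. Amer. Math. Soc. 146 (2018).

[CH] J. Cirici, G. Horel, *On the ℓ-adic homotopy type of configuration spaces*, arXiv:2606.31949.

[CT] F. R. Cohen, L. R. Taylor, *Computations of Gel'fand–Fuks cohomology, the cohomology of function spaces, and the cohomology of configuration spaces*, Lecture Notes in Math. 657 (1978).

[CW] R. Campos, T. Willwacher, *A model for configuration spaces of points*, Algebr. Geom. Topol. 23 (2023).

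[DHK] W. Dwyer, K. Hess, B. Knudsen, *Configuration spaces of products*, arXiv:1710.05093.

[Ep] D. B. A. Epstein, *The degree of a map*, Proc. London Math. Soc. 16 (1966).

[Fa] E. Fadell, *Generalized normal bundles for locally-flat imbeddings*, Trans. Amer. Math. Soc. 114 (1965).

[Fr] E. M. Friedlander, *Étale Homotopy of Simplicial Schemes*, Princeton, 1982.

[GK] T. Goodwillie, J. R. Klein, *Multiple disjunction for spaces of Poincaré embeddings*, J. Topol. 1 (2008).

[Go1] T. Goodwillie, *Calculus II*, K-Theory 5 (1992).

[Go2] T. Goodwillie, *Calculus III*, Geom. Topol. 7 (2003).

[I19] N. Idrissi, *The Lambrechts–Stanley model of configuration spaces*, Invent. Math. 216 (2019).

[I26] N. Idrissi, *Homotopy invariance of configuration spaces I: Highly connected manifolds*, arXiv:2612.11876.

[Jo] J.-P. Jourdan, *Invariance homotopique de certains espaces de configurations*, arXiv:math/0407002.

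[Kn] B. Knudsen, *Higher enveloping algebras*, Geom. Topol. 22 (2018).

[Le] N. Levitt, *Spaces of arcs and configuration spaces of manifolds*, Topology 34 (1995).

[LS] R. Longoni, P. Salvatore, *Configuration spaces are not homotopy invariant*, Topology 44 (2005).

[Lu] J. Lurie, *Higher Algebra*, 2017.

[Ma] C. Malin, *An elementary proof of the homotopy invariance of stabilized configuration spaces*, arXiv:2208.05947.

[MP] J. P. May, K. Ponto, *More Concise Algebraic Topology*, Chicago, 2012.

[Mz] B. Mazur, *Stable equivalence of differentiable manifolds*, Bull. Amer. Math. Soc. 67 (1961).

[Pe] D. Petersen, *Cohomology of generalized configuration spaces*, Compos. Math. 156 (2020).

[RS] G. Raptis, P. Salvatore, *A remark on configuration spaces of two points*, arXiv:1604.01558.

[Su] D. Sullivan, *Genetics of homotopy theory and the Adams conjecture*, Ann. of Math. 100 (1974).

[Wa] C. T. C. Wall, *Finiteness conditions for CW-complexes*, Ann. of Math. 81 (1965).

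[WG] J. D. Wiltshire-Gordon, *Configuration space in a product*, arXiv:1808.08894.

[Wh] G. W. Whitehead, *On products in homotopy groups*, Ann. of Math. 47 (1946).
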